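\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\vph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{\sc steady and shrinking breathers for ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Topping constructed nontrivial expanding breathers for Ricci flow. We construct nontrivial steady breathers, complete and of bounded curvature, in every dimension $n\geq5$. We also prove, with no curvature hypothesis, that every complete shrinking breather is a gradient soliton. For $n\geq5$ this determines exactly which scales occur for nontrivial breathers.
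\end{abstract}

Consider a smooth Ricci flow $g(t)$, $t\in[t_1,t_2]$, on a connected manifold $M$, complete at each time. We call it a \emph{breather} of scale $\la>0$ when some diffeomorphism $\vph$ of $M$ satisfies
$$\vph^*g(t_2)=\la g(t_1).$$
It is expanding, steady or shrinking according as $\la>1$, $\la=1$ or $\la<1$. It is \emph{trivial} if all its metrics agree up to scaling and diffeomorphism, as they do for a Ricci soliton.

On closed manifolds all breathers are trivial, by work of Ivey \cite{Iv1} and Perelman \cite{P}. Topping \cite{T} found nontrivial noncompact ones of every scale $\la>1$ in every dimension $n\geq2$, and L.~Chen \cite{LC} gave expanding K\"ahler examples; see also \cite{DOS}. For $\la\leq1$ we know only of rigidity theorems under additional hypotheses, e.g.\ \cite{QZ,LZ,YZ}. The strongest for $\la<1$ is that of Cheng and Zhang \cite{ChZ}, which assumes a lower Ricci bound. This note deals with the scales $\la\leq1$.

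\begin{thm}\label{steady}
For each $n\geq5$ there are a complete Ricci flow $g(t)$, $t\in\R$, on $\R^{n-2}\times S^2$ with uniformly bounded curvature, a diffeomorphism $\vph$ and a number $T>0$ such that
$$\vph^*g(t+T)=g(t)\qquad\text{for all }t,$$
but $g(0)$ and $g(T/4)$ are not isometric, even after scaling.
\end{thm}

\begin{thm}\label{shrink}
In any dimension, every complete shrinking breather is the flow of a gradient shrinking Ricci soliton.
\end{thm}

Together with \cite{T}, these show that \emph{for $n\geq5$, a nontrivial breather of scale $\la$ exists if and only if $\la\geq1$.} We do not decide whether nontrivial steady breathers exist in dimensions three and four.

It suffices to prove Theorem \ref{steady} for $n=5$. The product with $\R^{n-5}$ is then a breather, and it stays nontrivial by uniqueness of the de Rham decomposition.

For a steady gradient soliton $\Ric+\nabla^2f=0$ we write
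$$X=-\nabla f,\qquad \Delta_f=\Delta+\nabla_X,\qquad L=\Delta_f+2\Rm,$$
where $\Rm(h)_{ij}=R_{ikjl}h^{kl}$ and $\Rm(g)=\Ric$. Then $\nabla X=\Ric$ and $L\Ric=0$, and $-\Delta_ff=R+|\nabla f|^2$ is constant. The basic example is the cigar times a line,
$$g_0=dx^2+\tanh^2\!x\,d\theta^2+dy^2,\qquad X_0=2\tanh x\,\partial_x+2\partial_y .$$
Our construction uses the right-angled member of Lai's family of flying wings \cite{L1}. The following collects what we need from \cite[Theorem 1.1]{L2} and \cite[Theorems 1.4--1.7 and \S3]{L3}.

\begin{thm}[Lai]\label{lai}
There is a complete steady gradient soliton $(W,g_W,f)$, diffeomorphic to $\R^3$, with positive sectional curvature, $R+|\nabla f|^2=8$, and the following properties.
\begin{enumerate}
\item[(i)] It is invariant under $\mathbb Z_2\times O(2)$. The group $O(2)$ fixes a complete geodesic $\Gamma$, off which the metric is a warped product with circle fibres. The group $\mathbb Z_2$ acts by reflection in a surface $\Pi$, which meets $\Gamma$ orthogonally at the maximum point $o=\Gamma(0)$ of $f$.
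\item[(ii)] Its asymptotic cone is a quadrant, whose edges are the limit of $\Gamma$.
\item[(iii)] Along both ends of $\Gamma$ it converges smoothly to $g_0$. Moreover $R\leq Cd^{-2}$, where $d$ is the distance to $\Gamma$.
\end{enumerate}
\end{thm}

We normalise $f(o)=0$ and let $r$ be the distance to $o$, so that $-f$ is comparable to $r$ at infinity by concavity. The manifold $W$ has bounded geometry. Also $X\to X_0$ along the ends of $\Gamma$, because $X$ is tangent to $\Gamma$, $|X|^2\to4$ and $\nabla X=\Ric$.

The following picture may be useful. The breather lives on $W\times S^2$, with a very large sphere. Along one edge of $W$ we deform it into $N\times\R$, where $N$ is a linearly unstable four-dimensional soliton. The flow carries points along this edge towards the corner. An exponentially small periodic signal coming from infinity is amplified by the instability on its way, and is absorbed at the corner. Time-periodic fronts fed by an unstable state are familiar in pattern formation \cite{EW}.

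We shall find a periodic solution $(g(t),X(t))$ of
\begin{equation}\label{RF}
\partial_tg=-2\Ric(g)+\cL_Xg,
\end{equation}
an equation whose stationary solutions are the steady solitons. We use DeTurck's trick. Given a possibly time-dependent pair $(\bar g,\bar X)$, put $g=\bar g+h$ and $X=\bar X+V$, where $V^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij})$. Then \eqref{RF} becomes
\begin{equation}\label{DT}
\partial_th=\Delta_Lh+\cL_{\bar X}h+E+Q(h),\qquad E=-\partial_t\bar g-2\Ric(\bar g)+\cL_{\bar X}\bar g .
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian of $\bar g$, and $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$ with coefficients that are smooth in $h$. On a gradient soliton, $E=0$ and $\Delta_L+\cL_{\bar X}=L$.

The solitons $N$ are due to Ivey \cite{Iv2}. They deform the Riemannian Schwarzschild metric, whose instability goes back to \cite{GPY}. We need them at the other end of the family, near the cigar times a plane.

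\begin{lem}\label{ivey}
For small $\eta>0$ there is a complete steady gradient soliton
$$g_N=dx^2+a(x)^2d\theta^2+b(x)^2g_{S^2}$$
on $N=\R^2\times S^2$, with $b(0)=\eta^{-1/2}$, $f_N(0)=0$ and $R+|\nabla f_N|^2=4$, such that the following hold.
\begin{enumerate}
\item[(a)] $N$ has bounded geometry. Its curvature tensor tends to zero at infinity and annihilates no nonzero vector. Also $f_N\leq\min(0,C-x)$.
\item[(b)] As $\eta\to0$ we have $a\to\tanh x$, $f_N'\to-2\tanh x$ and $b'/b\to0$, uniformly on $[0,\infty)$ with all derivatives.
\item[(c)] There are a number $\beta$ and a steady soliton $dx^2+b_\infty^2g_{S^2}$ on $\{x\geq1\}$, with potential $f_\infty$, such that $a-\beta$, $f_N'-f_\infty'$, $\eta^{-1}\log(b_\infty/b)$ and their derivatives are $O(e^{-x})$, uniformly in $\eta$.
\item[(d)] The top $\Lambda$ of the spectrum of $L$ on symmetric $2$-tensors in $L^2(e^{-f_N})$ is a positive eigenvalue, and $\Lambda\to0$ as $\eta\to0$.
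\end{enumerate}
\end{lem}

\begin{proof}
With $p=a'/a$, $q=b'/b$ and $u=p+2q-f_N'$, the soliton equations are
\begin{equation}\label{ode}
p'=-up,\qquad q'=-uq+b^{-2},\qquad u'=-p^2-2q^2,\qquad u^2=4+p^2+2q^2+2b^{-2}.
\end{equation}
They imply $f_N''+uf_N'=-4$. Near $x=0$, put $B=b/b(0)$ and use $a$ as a radial coordinate in the Euclidean plane, with $dx=B^2e^{-f_N}da$. The system becomes
$$\Delta\log B=\eta B^2e^{-2f_N},\qquad \Delta f_N=-4B^4e^{-2f_N}.$$
This has a smooth radial solution with $\log B=f_N=0$ at the origin, depending smoothly on $\eta\geq0$. For $\eta=0$ it gives the cigar.

For $\eta>0$ and $x>0$ the equations give $p,q>0$ and $f_N'<0$. Hence $u>2$. Since $u$ decreases and bounds $p$ and $q$, the solution exists for all $x$. Moreover $q\leq\eta/2$, and $p\leq Ce^{-2x}$ for $x\geq1$, so $a$ converges exponentially to some $\beta$. This proves (b). As $\int q^2<\infty$ and $q'$ is bounded, $q\to0$, and then \eqref{ode} forces $b\to\infty$. The curvature operator is diagonal, with sectional curvatures
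$$K=p(u-p)>0,\qquad -q'-q^2,\qquad -pq<0,\qquad b^{-2}-q^2,$$
where $K$ belongs to the $(x,\theta)$-plane. The two strict signs persist at $x=0$. Now (a) follows.

For (c) we solve \eqref{ode} with $p=0$. Put $\delta=\log(b_\infty/b)$, $q_\infty=q+\delta'$ and $u_\infty=(4+2q_\infty^2+2b_\infty^{-2})^{1/2}$. The equation is
$$\delta''+2\delta'=(u-2)q-(u_\infty-2)q_\infty+b^{-2}(e^{-2\delta}-1).$$
The right side is $O(\eta e^{-4x})$ when $\delta\equiv0$, and has Lipschitz constant $O(\eta)$ for $|\delta|+|\delta'|=O(\eta)$. The operator $\partial_x^2+2\partial_x$ has a right inverse that is bounded from $e^{-x}C^0[1,\infty)$ to $e^{-x}C^1[1,\infty)$. The contraction mapping principle gives a solution with $|\delta|+|\delta'|\leq C\eta e^{-x}$. Setting $f_\infty'=2q_\infty-u_\infty$, we obtain (c).

For (d), let $\phi=a'>0$ and $h=\phi\,(dx^2+a^2d\theta^2)$. By \eqref{ode},
\begin{equation}\label{phi}
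\Delta_f\phi=(2q^2-2K)\phi,\qquad Lh=-2\phi\operatorname{diag}(q^2,\,-q^2,\,q'+pq,\,q'+pq)
\end{equation}
in the orthonormal frame adapted to $(x,\theta,S^2)$. Since $\phi b^2e^{-f_N}$ is constant, the squared norm of $h$ in $L^2(e^{-f_N})$ is a multiple of $\int aa'<\infty$. We have $\langle Lh,h\rangle=0$ but $Lh\neq0$, which is impossible for a nonpositive operator. So $\Lambda>0$. Next,
$$e^{-f_N/2}Le^{f_N/2}=\Delta-1-R/4+2\Rm$$
has essential spectrum in $(-\infty,-1]$, so $\Lambda$ is an eigenvalue. Finally, all the sectional curvatures except $K$ tend to zero uniformly as $\eta\to0$. Thus $2\langle\Rm(k),k\rangle\leq(2K+o(1))|k|^2$ for all symmetric $k$. Kato's inequality and the positive solution $\phi$ of \eqref{phi} give $\Lambda\leq o(1)$.
\end{proof}

Let $h_0$ be an eigentensor for $\Lambda$, and let $c=2/\beta$. On $N\times\R$ consider the soliton
$$G_1=g_N+dy^2,\qquad X_1=-\nabla f_N+c\,\partial_y .$$
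Let $\mu_0>0$ be the smaller root of $\mu^2-c\mu+\Lambda=0$. It tends to zero with $\eta$. Put $\nu=3\mu_0/2$. Fix $\omega>0$ so small that the root $\mu\notin\R$ of $\mu^2-c\mu+\Lambda=i\omega$ near $\mu_0$ satisfies $\re\mu<\nu<2\re\mu$. Then
$$k_1=\re(e^{i\omega t-\mu y})\,h_0$$
solves $\partial_tk_1=Lk_1$ and has period $T=2\pi/\omega$.

\begin{lem}\label{end}
For small $\ep>0$, equation \eqref{DT} with background $(G_1,X_1)$ has a smooth $T$-periodic solution $k=\ep k_1+k_2$ on $\{y>0\}$. For $j\leq10$, with $C$ independent of $\ep$,
$$|\nabla^jk_1|\leq Ce^{f_N/2-y\re\mu},\qquad |\nabla^jk_2|\leq C\ep^2e^{f_N/2-\nu y}.$$
\end{lem}

\begin{proof}
Let $\|k\|_m$ be the norm of $e^{\nu y-f_N/2}k$ in $H^1(\R/T\mathbb Z;H^m(N\times\R))$, and take $m=20$. Conjugation by this weight turns $\partial_t-L$ into
$$\big(\partial_t-(c-2\nu)\partial_y\big)-A,\qquad A=\Delta-1-R/4+2\Rm+\nu^2-c\nu .$$
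The first term is skew-adjoint and commutes with the self-adjoint operator $A$. The curvature term does not act on the components involving $dy$, so $A\leq\Lambda+\nu^2-c\nu<0$. By the Fourier transform in $(t,y)$ and elliptic regularity for $A$, the operator $\partial_t-L$ has an inverse that is bounded from $\|\cdot\|_m$ to $\|\cdot\|_{m+2}$.

Let $\chi(y)$ be smooth, equal to $0$ for $y\leq-1$ and to $1$ for $y\geq0$. We solve
$$k_2=(\partial_t-L)^{-1}Q\big(\chi\,(\ep k_1+k_2)\big).$$
Let $\|\cdot\|'$ be the norm $\|\cdot\|_{m+2}$ with the weight replaced by its square root. Since $e^{-f_N/2}h_0$ lies in every Sobolev space and $2\re\mu>\nu$, we have $\|\chi k_1\|'<\infty$. The weight is bounded below on $\{y\geq-1\}$, so $\|\chi k_2\|'\leq C\|k_2\|_{m+2}$. As $H^1(H^m)$ is an algebra, small tensors $k,\tilde k$ supported in $\{y\geq-1\}$ satisfy
$$\|Q(k)-Q(\tilde k)\|_m\leq C(\|k\|'+\|\tilde k\|')\,\|k-\tilde k\|'.$$
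So there is a fixed point with $\|k_2\|_{m+2}\leq C\ep^2$. Sobolev embedding gives the estimates, and parabolic regularity gives smoothness on $\{y>0\}$.
\end{proof}

We turn to the wing. On $W$ put
$$\Theta=2|\Ric|^2/R,\qquad \cS=\Delta_f+\Theta,$$
so that $\cS R=0$. Positivity of the sectional curvature gives $\Theta<R$. The Harnack inequality for $R$ and interior estimates for $L\Ric=0$ give $|\nabla^j\Ric|\leq C_jR$. Every $2$-tensor $H$ satisfies
\begin{equation}\label{AC}
2\langle\Rm(H),H\rangle\leq\Theta|H|^2 .
\end{equation}
For symmetric $H$ this is the inequality of Anderson and Chow \cite{AC}. For skew $H$ it says that $R$ times any sectional curvature is at most $|\Ric|^2$, which follows by diagonalising the curvature operator.

\begin{lem}\label{barrier}
For each $\gamma\in(0,1)$ there are $c_1>0$ and a function $w$ on $W$, comparable to $e^{\gamma f}$, with $|\nabla^jw|\leq C_jw$ and $\cS w\leq-c_1w$.
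\end{lem}

\begin{proof}
Let $w_1=R^{1-\gamma}e^{\gamma f}$. Direct computation gives
\begin{align*}
\cS e^{\gamma f}&\leq\big(R-8\gamma(1-\gamma)\big)e^{\gamma f},\\
\cS w_1&=-\gamma\big[R-\Theta+(1-\gamma)|\nabla(\log R-f)|^2\big]w_1 .
\end{align*}
The square bracket is positive, and it tends to $4(1-\gamma)$ at infinity on each set where $d$ is bounded. It is therefore bounded below by a positive constant on $\{R\geq4\gamma(1-\gamma)\}$. Take $w=e^{\gamma f}+Aw_1$ with $A$ large.
\end{proof}

We need an exponential rate in Theorem \ref{lai}(iii). We obtain it from a harmonic vector field, a method used by Brendle \cite{Br} and Lai \cite{L3} to find Killing fields. Call a tensor \emph{negligible} if it and each of its derivatives is $O(e^{-\kappa r})$ for some $\kappa>0$, which may depend on the order of the derivative.

\begin{lem}\label{wing}
Outside a compact set, $W$ has coordinates $(x,y,\theta)$, with $x,y\geq0$ and the circles over $\{xy=0\}$ collapsed to $\Gamma$, such that the reflection in $\Pi$ exchanges $x$ and $y$, and such that $g_W-g_0$ and $X-X_0$ are negligible on $\{x\leq y+2\}$.
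\end{lem}

\begin{proof}
\emph{Step 1: decay away from $\Gamma$.}
Let $\sigma$ be a shortest geodesic from $\Gamma$ to a point at distance $d$. At its endpoint,
$$\langle X,\sigma'\rangle=\int_\sigma\Ric(\sigma',\sigma')\geq c_0\min(d,1)$$
for some $c_0>0$, by positivity of the curvature and Theorem \ref{lai}(iii). So $d$ increases at least at this rate along the flow of $X$.

As $d\to\infty$, the curvature, its derivatives and $\nabla X$ tend to zero. Averaging $d\circ\exp$ over tangent balls of a large fixed radius therefore gives, for large $d_0$, a smooth function $\tilde d$ on $\{d\geq d_0\}$ with bounded derivatives and
$$|\tilde d-d|\leq C,\qquad |\nabla\tilde d|\leq2,\qquad \Delta_f\tilde d\geq c_0/2 .$$
Recall that $\Theta\leq Cd^{-2}$. Taking $\kappa$ small and enlarging $d_0$, we obtain
$$\cS\tilde d^{-1}\leq-\tfrac14c_0\tilde d^{-2},\qquad \cS e^{-\kappa\tilde d}\leq-\tfrac14c_0\kappa e^{-\kappa\tilde d}.$$
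The first inequality gives a comparison principle.
\begin{itemize}
\item[$(*)$] Let $v\leq Cd^{-2}$ be Lipschitz on a domain in $\{d>d_0\}$, with $v\leq0$ on the boundary. If $v$ is smooth and $\cS v\geq0$ wherever $v>0$, then $v\leq0$.
\end{itemize}
Indeed, a positive supremum of $v\tilde d$ would be approached at bounded $d$ and away from the boundary, contrary to the Omori--Yau maximum principle. Applying $(*)$ to $R-Ce^{-\kappa\tilde d}$ gives $R\leq Ce^{-\kappa d}$.

Let $J=\partial_\theta$ be the Killing field. It commutes with $X$, so $X|J|^2=2\Ric(J,J)$. Integrating along flow lines from $\{d=1\}$ shows that $J$ is bounded. Hence $\nabla^2J=\Rm*J=O(e^{-\kappa d})$, and Taylor's formula along geodesics of length $d/2$ shows that $\nabla J\to0$ as $d\to\infty$. Integrating along the flow of $X$ from infinity gives $\nabla J=O(e^{-\kappa d})$.

\emph{Step 2: a harmonic vector field.}
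Put $Y_0=\frac14(X+J\times X)$. Its derivatives are $O(e^{-\kappa d})$. For a suitable orientation,
$$Y_0\to\tfrac12(1+\tanh^2x)\,\partial_y\qquad\text{along }\Gamma(y)\text{ as }y\to+\infty.$$
Cut off $e^{-\kappa\tilde d}$ near $\{d=d_0\}$ and add a large multiple of $R$. Since $\Delta_fR=-2|\Ric|^2$, the result is a function $z$, comparable to $e^{-\kappa d}$, with $\Delta_fz\leq-z/C$. Solving Dirichlet problems on an invariant exhaustion with $z$ as a barrier, we find an $SO(2)$-invariant field $Y$ with
$$\Delta_fY=0,\qquad |Y-Y_0|\leq Ce^{-\kappa d}.$$
The tensor $H=\nabla Y$ is $O(e^{-\kappa d})$ by interior estimates. Commuting derivatives gives $LH=0$, so $\cS|H|\geq0$ by \eqref{AC}.

Let $Y_\infty$ be a limit of $Y$ along $\Gamma(y)$ as $y\to+\infty$. Then $Y_\infty-\partial_y$ is $\Delta_f$-harmonic on $(g_0,X_0)$ and is $O(e^{-\kappa x})$. It vanishes by the maximum principle, since $\Delta_f\cosh^{-\kappa}x\leq-\kappa\cosh^{-\kappa}x$ for $\kappa\leq1$. So along this end $Y\to\partial_y$ and $H\to0$.

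\emph{Step 3: decay along the edge.}
Let $\Omega$ be the closed half of $W$ that is bounded by $\Pi$ and contains this end. The surface $\Pi$ is invariant under the flow of $X$, and $|Xf|\leq8$, so Step 1 gives $d\geq|f|/C-C$ on $\Pi$. Hence for small $\gamma$ the function $w$ of Lemma \ref{barrier} satisfies $|H|\leq C_1w$ on $\Pi$.

For $\delta>0$ let $m$ be the supremum of $|H|/(w+\delta R)$ over $\Pi\cup(\Omega\cap\{d\leq d_0\})$. It is finite, and by $(*)$ it is also the supremum over $\Omega$. The ratio tends to zero at infinity in $\Omega\cap\{d\leq d_0\}$. So if $m>C_1$, the supremum is attained in the interior of $\Omega$. This is impossible, because $\cS(|H|-mw-m\delta R)>0$. Letting $\delta\to0$ gives $|H|\leq C_1w$ on $\Omega$. Near $\Pi$ we also have $|H|\leq Ce^{-\kappa d}$. With interior estimates, $H$ is therefore negligible on the $10$-neighbourhood $\Omega'$ of $\Omega$.

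\emph{Step 4: coordinates.}
Let $\Psi(x,y,\theta)$ be the normal exponential map of $\Gamma$, based at $\Gamma(y)$ with $y$ large. We follow each normal geodesic for as long as $x\leq3y$ and it stays in $\Omega'$. On it $f\leq f(\Gamma(y))$ by concavity, so negligible quantities are exponentially small in $y$.

In this paragraph, equalities hold up to negligible errors. By symmetry $Y$ is tangent to $\Gamma$, so $Y=\Gamma'$ there, and $Y$ is parallel along the normal geodesics. Since $\Rm(\cdot,\cdot)Y=0$, we have $\Ric=\frac R2(g_W-Y^\flat\otimes Y^\flat)$ and $\nabla\langle X,Y\rangle=0$. Hence $X=\xi\partial_x+2Y$, where $\xi\geq0$, $\xi(0)=0$ and
$$\partial_x\xi=R/2=2-\xi^2/2 .$$
It follows that $\xi=2\tanh x$ and $R=4\cosh^{-2}x$. The curvature tensor in a parallel frame thus equals that of $g_0$. Jacobi fields of $g_0$ grow at most linearly, so the Jacobi equation gives $\Psi^*g_W=g_0$ and $\Psi^*X=X_0$. Differentiating the Jacobi equation bounds the higher derivatives of these differences polynomially in $y$, so they too are negligible, by interpolation.

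Every point of $\Omega$ is joined to $\Gamma$ by a shortest geodesic in $\Omega$. By Theorem \ref{lai}(ii), this gives coordinates with $x\leq2y$ for all distant points, including those of $\Pi$. As $\Pi$ is tangent to $X$, the normal geodesics meet it transversally. They first do so at $x=x_*(y)$, the graph of an integral curve of $\Psi^*X$. After translating $y$, the function $x_*(y)-y$ is negligible. The map $\Psi$ from $\{x\leq x_*(y)\}$ to the end of $\Omega$ is a proper local diffeomorphism that respects the boundaries. It has degree one, as one sees over $\Gamma$, so it is a diffeomorphism. Near the diagonal, the reflection in $\Pi$ differs negligibly from $(x,y)\mapsto(y,x)$. We alter $\Psi$ negligibly to make the two agree, and extend it by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{steady}]
We work on $M=W\times S^2$, with the coordinates of Lemma \ref{wing}.

\emph{An approximate solution.}
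For large $x+y$ we have two exact solutions of \eqref{RF}. On $\{x\leq y+2\}$ we use the periodic solution $(G_1+k,X_1+V)$ of Lemma \ref{end}. We take $\ep=\ep(\eta)$ so small that $k$, $\partial_tk$ and $V$ are at most $\eta e^{-x/2}$ in $C^5$. On $\{y\leq x+2\}$ we use the product of the soliton of Lemma \ref{ivey}(c) with a cigar:
\begin{gather*}
G_2=dx^2+b_\infty^2g_{S^2}+dy^2+\beta^2\tanh^2(y/\beta)\,d\theta^2,\\
X_2=-f_\infty'\,\partial_x+c\tanh(y/\beta)\,\partial_y .
\end{gather*}
On the overlap the two differ by $O(e^{-\kappa r})$ in $C^5$, with constants independent of $\eta$. This is the reason for the choice $c=2/\beta$.

Join these pairs by a cutoff across $\{|x-y|\leq1\}$. Join the result to $(g_W+\eta^{-1}g_{S^2},-\nabla f)$ by a cutoff across $\{D\leq x+y\leq D+1\}$. We obtain a smooth $T$-periodic pair $(\bar g,\bar X)$ on $M$.

Fix $\kappa$ so that it also serves in Lemma \ref{wing} for derivatives of order at most five. Fix $w$ from Lemma \ref{barrier}, with $\gamma$ so small that $w\geq e^{-\kappa r/2}/C$. Let $\|h\|_{j,\alpha}$ be the supremum, over unit parabolic cylinders of $\bar g$, of $w^{-1}$ times the parabolic $C^{j,\alpha}$ norm of $h$. Write $o(1)$ for quantities that can be made arbitrarily small by taking first $D$ large and then $\eta$ small.

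For $x+y\geq D+1$, the error $E$ of \eqref{DT} vanishes off the diagonal strip and is $O(e^{-\kappa r})$ on it. For fixed $D$, as $\eta\to0$, it tends to zero inside the annulus $\{D\leq x+y\leq D+1\}$ and is eventually $O(e^{-\kappa r})$ on that annulus, by Lemmas \ref{ivey} and \ref{wing}. Therefore
$$\|E\|_{0,\alpha}=o(1).$$
The same lemmas show that $(\bar g,\bar X)$ is $o(1)$-close in $C^5$, on all of $M$, to $(g_W+\bar b^2g_{S^2},-\nabla f)$. Here $\bar b$ is a function on $W$ for which $1/\bar b$ and the derivatives of $\log\bar b$ are $o(1)$. In particular $\bar g$ has uniformly bounded geometry, and its curvature tensor differs from that of $W$ by $o(1)$.

\emph{The correction.}
Suppose $(\partial_t-\Delta_L-\cL_{\bar X})h=F$. Then
$$(\partial_t-\Delta-\bar X)|h|^2=-2|\nabla h|^2+4\langle\Rm(h),h\rangle+2\langle E,h^2\rangle+2\langle F,h\rangle .$$
By \eqref{AC} and Lemma \ref{barrier}, for large $D$ and small $\eta$ the operator $P=\partial_t-\Delta-\bar X-\Theta-c_1/4$ satisfies
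$$P|h|\leq|F|,\qquad Pw\geq\tfrac12c_1w .$$
By the maximum principle, the solution that starts from zero at any time obeys $|h|\leq2c_1^{-1}\|F\|_{0,\alpha}\,w$. When $F=0$, a bounded quotient $|h|/w$ decays exponentially in time. Now let $F$ be $T$-periodic, start at time $-jT$ and let $j\to\infty$. We obtain a unique $T$-periodic solution $h=\mathcal GF$ of finite norm. Schauder estimates give $\|\mathcal GF\|_{2,\alpha}\leq C\|F\|_{0,\alpha}$, with $C$ independent of $D$, $\eta$, $\ep$ and $T$.

Since $w$ is bounded, the map $h\mapsto\mathcal G(E+Q(h))$ is a contraction of a small ball in $\|\cdot\|_{2,\alpha}$. Its fixed point is smooth by parabolic regularity. It gives a $T$-periodic solution $(g(t),X(t))$ of \eqref{RF} that is complete, with bounded curvature and bounded $X$. The flow $\Phi_t$ of $-X(t)$ thus exists for all time, and $\Phi_{t+T}=\Phi_t\circ\Phi_T$. So $\Phi_t^*g(t)$ is a Ricci flow with the stated periodicity, for $\vph=\Phi_T^{-1}$.

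\emph{Nontriviality.}
We take $\eta$ so small that $w=o(e^{-y\re\mu})$ as $y\to\infty$. This is possible because $\gamma$ was fixed first and $\mu_0\to0$. Then, for bounded $x$,
$$g(t)=G_1+\ep k_1+o(e^{-y\re\mu})\qquad\text{in }C^2 .$$
The nullity of the curvature of $G_1$ is spanned by $\partial_y$. So for large $y$ there is a unit vector $e$, unique up to sign, that minimises $|\Rm_{g(t)}(e,\cdot,\cdot,\cdot)|$, and $e=\pm\partial_y+O(e^{-y\re\mu})$. Consider the isometry invariant $\mathcal I=|\Rm_{g(t)}(e,\cdot,e,\cdot)|$. The curvature of $G_1$ contributes to it only quadratically in $e\mp\partial_y$, so
\begin{equation}\label{inv}
\mathcal I=\tfrac\ep2\,|h_0|\,\big|\re(\mu^2e^{i\omega t-\mu y})\big|+o(e^{-y\re\mu}).
\end{equation}

Suppose there is a homothety from $g(0)$ to $g(T/4)$. The pointed limits of either metric at infinity are $N\times\R$, which occurs exactly when $x$ stays bounded, a cigar times $\R^3$, and a flat space. So along a sequence $y_j\to\infty$, after translating the source by $y_j$ and the target by suitable $y_j'\to\infty$, the homothety converges to a homothety of $N\times\R$. This limit must be an isometry $(z,s)\mapsto(\psi(z),\pm s)$. In particular the original map is an isometry, and preserves $\mathcal I$.

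Divide the pair $(e^{-\mu y_j},\,ie^{-\mu y_j'})$ by the larger of its two moduli, and pass to a limit $(A,A')\neq0$. By \eqref{inv},
$$|h_0(z)|\,|\re(\mu^2Ae^{-\mu s})|=|h_0(\psi(z))|\,|\re(\mu^2A'e^{\mp\mu s})|$$
for all $z$ and $s$. Taking the supremum over $z$ removes $h_0$. Since $\re\mu>0$, both exponents must be $-\mu s$. Since $\mu\notin\R$, it follows that $A'=\pm A$. But $|A'|=|A|$ forces $y_j-y_j'\to0$, and hence $A'=iA$. This contradiction completes the proof.
\end{proof}

The proof of Theorem \ref{shrink} is independent of the above. As in \cite{LZ,ChZ}, we first extend the breather to an ancient flow. We then find a periodic solution of the conjugate heat equation and show that it gives equality in Perelman's monotonicity. Huang and Peng \cite{HP} recently proved that monotonicity without curvature bounds, by truncating the entropy and by estimating the Fisher information through duality with a forward heat flow. We use scale-invariant versions of both devices, and give the details because we need the equality case.

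\begin{proof}[Proof of Theorem \ref{shrink}]
Translate time so that $t_2=\la t_1<0$, and extend the flow to all $t<0$ by $\vph^*g(\la t)=\la g(t)$. The extension is smooth, because the metric determines all time derivatives of a Ricci flow. By B.-L.~Chen's theorem on complete ancient flows \cite{Ch}, $R\geq0$. Write $\tau=-t$ and $\Box=\partial_t-\Delta$. Call a function \emph{periodic} if it is invariant under $(x,t)\mapsto(\vph(x),\la t)$.

\emph{Cutoffs.}
Choose a smooth curve with $\gamma(\la t)=\vph(\gamma(t))$, and let $d$ be the $g(t)$-distance to $\gamma(t)$. By completeness and smoothness, $d$ is locally Lipschitz, and proper over compact time intervals. By periodicity, $|\gamma'|\leq C/\sqrt\tau$, and $|\Rm|\leq C/\tau$ where $d\leq\sqrt\tau$. Perelman's distance estimate \cite[Lemma 8.3(a)]{P} then gives $\Box d\geq-C/\sqrt\tau$ where $d>\sqrt\tau$, in the barrier sense and hence in distributions.

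Let $\rho=\zeta(d/\sqrt\tau)$, where $\zeta$ is smooth and nondecreasing, $\zeta=2$ on $[0,1]$, and $\zeta(s)=s$ for $s\geq3$. Then $\rho$ is periodic and $\Box\rho\geq(\rho/2-C)/\tau$. The periodic cutoffs $\chi_k=(1-\rho/k)_+$ increase to $1$, and on compact time intervals
\begin{equation}\label{cut}
\Box\chi_k\leq C/k,\qquad \Box\chi_k^2\leq C/k,\qquad |\nabla\chi_k|\leq C/k .
\end{equation}

\emph{A periodic conjugate heat flow.}
Let $u_0$ be the minimal nonnegative solution of $\partial_tu=-\Delta u+Ru$ for $t\leq-1$ that starts from a smooth compactly supported probability density. Its mass is at most $1$, by Dirichlet exhaustion. Testing with $\chi_k$ shows that the mass equals $1$; cf.\ \cite{KP}. Since $\Box\min(\sqrt\tau\rho,k)\geq-C/\sqrt\tau$, testing with this function gives $\int\rho u_0\leq C$ for all $t\leq-1$.

The solutions $u_j(x,t)=\la^{-jn/2}u_0(\vph^{-j}(x),\la^{-j}t)$ have the same mass and satisfy the same bound. By local parabolic estimates, a subsequence of the averages $\frac1J\sum_{j=J}^{2J-1}u_j$ converges smoothly on compact subsets of $M\times(-\infty,0)$. The limit $u$ has mass $1$, by the bound on $\int\rho u_j$, and so is positive. Shifting $j$ by one changes the average by at most $2/J$ in $L^1$. Hence, if we write $u=\tau^{-n/2}e^{-f}$, the function $f$ is periodic. It satisfies
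\begin{equation}\label{feq}
\partial_tf=-\Delta f+|\nabla f|^2-R+\frac n{2\tau}.
\end{equation}
Define
$$G(t)=\int\Big(\tau^2(|\nabla f|^2+R)-\frac{n\tau}2\Big)u\ \in(-\infty,\infty],$$
so that $G(\la t)=\la G(t)$.

\emph{The mean of $G$ vanishes.}
For a bounded smooth function $\Phi\geq0$, equation \eqref{feq} and integration by parts give
$$\frac d{dt}\int\chi_k\Phi(f)u=\int\Big[\chi_k\Phi'\cdot\Big(\frac n{2\tau}-|\nabla f|^2-R\Big)+\chi_k\Phi''|\nabla f|^2+\Phi\,\Box\chi_k\Big]u .$$
The left side integrates to zero over $[t_1,t_2]$, and the last term is at most $Ck^{-1}\sup\Phi$. Take $\Phi(f)=m(\frac\pi2\pm\arctan\frac fm)$, for which $|\Phi''|\leq|\Phi'|/m$ and $\Phi'\to\pm1$. Let $k\to\infty$ and then $m\to\infty$. The plus sign and monotone convergence give $\int_{t_1}^{t_2}G\tau^{-2}dt\leq0$. In particular $G$ is finite almost everywhere. The minus sign and dominated convergence then give the reverse inequality. Thus
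\begin{equation}\label{mean}
\int_{t_1}^{t_2}G\,\tau^{-2}\,dt=0 .
\end{equation}

\emph{A comparison principle.}
Let $z$ be smooth on $M\times[s_1,s_2]$, with $\Box z\geq0$, with $z(s_1)$ bounded below, and with negative part $z_-\in L^2(u\,dg\,dt)$. We claim that $z$ is bounded below and that
\begin{equation}\label{comp}
\int zu\,\Big|_{s_2}\geq\int zu\,\Big|_{s_1}+\int_{s_1}^{s_2}\!\!\int u\,\Box z .
\end{equation}
We may assume $z(s_1)\geq0$. Let $\Psi\geq0$ be convex and nonincreasing, with $\Psi'^2\leq2\Psi\Psi''$. Then \eqref{cut} and Cauchy--Schwarz give
$$\frac d{dt}\int\chi_k^2\Psi(z)u\leq\int\chi_k^2\Psi'(z)\,u\,\Box z+\frac Ck\int\Psi(z)u .$$
The choice $\Psi(z)=z_-^2$, with $k\to\infty$, shows that $z\geq0$. The choice $\Psi(z)=me^{-z/m}$, with $k\to\infty$ and then $m\to\infty$, gives \eqref{comp}.

\emph{Rigidity.}
Let $s_1<s_2$ be times at which $G$ is finite. Let $v$ be a bounded solution of $\Box v=0$ with $v(s_1)\in C_c^\infty(M)$, obtained by Dirichlet exhaustion. We have $\Box v^2=-2|\nabla v|^2$ and $\Box|\nabla v|^2=-2|\nabla^2v|^2$. Apply the claim in turn to $-v^2$, to $-(1+|\nabla v|^2)^{1/2}$ and to $-|\nabla v|^2$. It shows in turn that $\nabla v\in L^2(u\,dg\,dt)$, that $\nabla v$ is bounded, and that $\nabla^2v\in L^2(u\,dg\,dt)$. Since $R\geq0$, the claim now applies to
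$$Z=\tau^2R+2\tau\Delta v-|\nabla v|^2-\frac{n\tau}2,\qquad\text{for which}\qquad \Box Z=2\Big|\tau\Ric+\nabla^2v-\frac g2\Big|^2 .$$
Put $e(t)=\int|\nabla v-\tau\nabla f|^2u$. Whenever $G$ is finite, integration by parts against $\chi_k$ gives $\int Zu=G-e$. So \eqref{comp} reads
\begin{equation}\label{key}
e(s_2)+2\int_{s_1}^{s_2}\!\!\int\Big|\tau\Ric+\nabla^2v-\frac g2\Big|^2u\ \leq\ G(s_2)-G(s_1)+e(s_1).
\end{equation}
We can make $e(s_1)$ arbitrarily small, by first truncating $\tau f$ and then cutting it off. Hence $G(s_2)\geq G(s_1)$. Taking $s_2=\la s_1$ gives $G\leq0$ almost everywhere, and then \eqref{mean} gives $G=0$ almost everywhere.

Fix $s_1$ with $G(s_1)=0$, and take solutions $v_i$ with $e(s_1)\to0$. By \eqref{key}, $\nabla v_i\to\tau\nabla f$ and $\tau\Ric+\nabla^2v_i-g/2\to0$ in $L^2_{\rm loc}$ for $t>s_1$. As $s_1$ can be arbitrarily negative,
$$\Ric+\nabla^2f=\frac g{2\tau}$$
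everywhere. Therefore $\partial_t(g/\tau)=\cL_{\nabla f}(g/\tau)$, and \eqref{feq} becomes $\partial_tf=|\nabla f|^2$. So $f$ is constant along the trajectories of $-\nabla f$. It is also proper over compact time intervals, by the quadratic lower bound of Cao and Zhou \cite{CZ}. The trajectories thus exist for all $t<0$, and their flow pulls $g/\tau$ back to a fixed metric.
\end{proof}

\begin{rem}
A complete shrinking Ricci soliton whose vector field is complete generates a shrinking breather. By Theorem \ref{shrink} it is a gradient soliton. This removes the lower Ricci bound from the corresponding corollary in \cite{ChZ}.
\end{rem}

\begin{rem}
On a surface, a steady breather of bounded curvature is flat or a cigar, by the classification in \cite{DS,Chu}. Our construction needs a linearly unstable steady soliton of dimension $n-1$. There is none in dimension three, by \eqref{AC} and $\cS R=0$. An example in dimension three or four would therefore need a different mechanism.
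\end{rem}

\end{document}
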